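# Width-Independent Accelerated Bregman Methods: Positive Semidefinite Programs in Õ(1/ε) Iterations

Claude

*Autonomous unpublished manuscript*

## Abstract

We study acceleration in entropy geometry when no useful global curvature bound is available. Relative smoothness alone does not permit acceleration in this geometry, and we show that positivity does. Our main result is a deterministic method that solves a packing semidefinite program and its covering dual to relative accuracy $\varepsilon$ in $O(\varepsilon^{-1}\log(2n)\log(2nd/\varepsilon))$ iterations, for any $n$ positive semidefinite matrices of order $d$. The best width-independent bounds known to us are $\tilde O(\varepsilon^{-2})$. The same mechanism gives an $\tilde O(k^{-2})$ rate for convex objectives with concave, nondecreasing partial derivatives, under two scale conditions. This rate needs neither triangle scaling nor an interior minimizer, and its constant is polylogarithmic in the dimension. In particular, the capacity of a classical–quantum channel with $n$ inputs can be computed with $O(\varepsilon^{-1/2}\log^3(2n/\varepsilon))$ gradient evaluations.

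## 1 Introduction

We consider two problems over the nonnegative orthant. The first is the *positive semidefinite program* (SDP) defined by matrices $A_1,\dots,A_n\succeq0$ of order $d$, together with its dual:

$$
\max_{x\ge0}\Big\{\mathbf 1^\top x:\ \sum_i x_iA_i\preceq I\Big\},\qquad
\min_{Y\succeq0}\big\{\operatorname{tr}Y:\ \operatorname{tr}(A_iY)\ge1\ \text{for all } i\big\}. \tag{1}
$$

The second is

$$
\min_{x\in\mathbb R^n_+} f(x), \tag{2}
$$

where $f$ is convex and is accessed through its gradient. In both problems the natural Bregman kernel is the entropy, and global curvature constants can be arbitrarily large. For (1), the relevant constant is the *width*, namely $\max_i\|A_i\|$ times the optimal value.

**Related work.** Relative smoothness gives Bregman gradient methods an $O(k^{-1})$ rate [5, 15]. This rate cannot be improved for general kernels [9], and Aguirre and Ostrovskii [1] prove an $\Omega(k^{-1})$ lower bound for the entropy itself. Hanzely, Richtárik and Xiao [10] obtain faster rates under triangle scaling.

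Yamashita, Takahashi and Takeda [23], whose paper is our starting point, replace triangle scaling by an acceptance test and allow an entropic auxiliary geometry. Their a priori $O(k^{-2})$ guarantee assumes an interior minimizer. Its constant depends on a compact set containing the iterates. They nevertheless observe fast convergence on D-optimal design, where minimizers may lie on the boundary.

Width-independent algorithms began with linear programs [16] and were extended to (1) by Jain and Yao [13]. The iteration count was later reduced to $\tilde O(\varepsilon^{-3})$ [2, 19] and $\tilde O(\varepsilon^{-2})$; see [14, 22]. Mirror-prox and smoothing need only $\tilde O(\varepsilon^{-1})$ iterations, but their bounds grow with the width [17, 18]. For linear programs, a width-independent $\tilde O(\varepsilon^{-1})$ dependence is known for sequential coordinate methods [3]. Diakonikolas and Kornowski [8] have very recently studied the oracle complexity of packing and covering linear programs, and we claim no priority for the diagonal case of (1).

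**Acceleration without global constants.** These two lines of work meet the same obstacle. Consider the usual smoothing of (1),

$$
\mu\operatorname{tr}\exp\Big(\mu^{-1}\Big(\sum_ix_iA_i-I\Big)\Big)-\mathbf 1^\top x .
$$

It is $O(1/\mu)$-smooth relative to the entropy wherever its gradient and $\sum_ix_iA_i$ are bounded. With $\mu\approx\varepsilon$, a rate $k^{-1}$ corresponds to $\varepsilon^{-2}$ iterations, and a rate $k^{-2}$ would correspond to $\varepsilon^{-1}$. This suggests the following question.

> *Is there a structural property, shared by the standard applications of entropic methods, that gives accelerated rates with no dependence on width or on distance to the boundary?*

**Contributions.** We show that positivity is such a property.

- **Positive SDPs.** We solve both programs in (1) in $\tilde O(\varepsilon^{-1})$ iterations, independently of the width and without any commutativity assumption (Theorem 1).
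- **Smooth objectives.** We identify a black-box class on which an entropic accelerated method has an a priori $\tilde O(k^{-2})$ rate, including at boundary minimizers (Theorem 2).
- **One mechanism.** Both methods keep an exponentiated variable above a small floor. We prove that the floor forces the curvature along the iterates to remain bounded, so no acceptance test is needed.

**Table 1.** Iteration bounds for accuracy $\varepsilon$.

| Method | Problem | Iterations | Other dependence |
|---|---|---|---|
| Mirror-prox, smoothing [17, 18] | (1) | $\tilde O(\varepsilon^{-1})$ | width |
| Width-independent solvers [14, 22] | (1) | $\tilde O(\varepsilon^{-2})$ | logarithms |
| **Algorithm 1** | (1) | $\tilde O(\varepsilon^{-1})$ | logarithms |
| Multiplicative methods [7, 11, 24] | Section 4 | $O(\varepsilon^{-1})$ | $\log n$ |
| GA-BPGc [23] | relatively smooth, interior minimizer | $O(\varepsilon^{-1/2})$ | compact-set constant |
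| **Algorithm 2** | (2), Assumption 2 | $\tilde O(\varepsilon^{-1/2})$ | $L\lVert x^\star\rVert_1$, logarithms |

**Notation.** We write $|x|=\sum_ix_i$ for $x\ge0$. Inequalities, products, maxima and scalar functions of vectors act componentwise. Matrices are real symmetric or Hermitian, $\preceq$ is the Löwner order, and $\|\cdot\|$ and $\|\cdot\|_{\rm F}$ are the operator and Frobenius norms. Put $\mathcal Ax=\sum_ix_iA_i$ and $(\mathcal A^*Y)_i=\operatorname{tr}(A_iY)$. The relative entropy is

$$
D(Y,Z)=\operatorname{tr}(Y\log Y-Y\log Z-Y+Z),
$$

with the same definition for vectors, viewed as diagonal matrices. Finally, $D_f(y,x)=f(y)-f(x)-\langle\nabla f(x),y-x\rangle$. Logarithms are natural and arithmetic is exact.

## 2 Proposed algorithms: entropic steps with a floor

### 2.1 Positive semidefinite programs

**Assumption 1.** The matrices $A_i\succeq0$ are nonzero, and $\min_i\|A_i\|=1$.

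The normalization is achieved by a common rescaling. No upper bound on $\|A_i\|$ is imposed.

> **Algorithm 1: two-speed mirror method.**
>
> *Input:* a horizon $N\ge1$.
>
> Set $\Lambda=\log(100ndN)$, $\eta=1/400$, $m=\lceil3\Lambda/\eta\rceil$ and $\beta=1/m$.
>
> Set $x_{0,i}=1/(n\|A_i\|)$ and $S_0=-(\log d)I$.
>
> For $k=1,\dots,N$:
>
> 1. **Prediction.** $Y_k=\exp\big(S_{k-1}+\eta(\mathcal Ax_{k-1}-I)\big)$ and $h_k=\mathcal A^*Y_k$.
> 2. **Vector update.** $x_k=x_{k-1}\exp\big(\beta(\mathbf 1-h_k)\big)$.
> 3. **Mirror update.** $\hat S_k=S_{k-1}+\eta(\mathcal Ax_k-I)$.
> 4. **Floor.** Obtain $S_k$ from $\hat S_k$ by raising every eigenvalue below $-\Lambda$ to $-\Lambda$.
>
> *Output:* $\bar x=\frac1N\sum_{k=1}^Nx_k$ and $\bar Y=\frac1N\sum_{k=1}^NY_k$.

**Prediction.** Steps 1 and 3 are optimistic mirror descent [20] in the geometry of matrix multiplicative weights [4].

**Floor and two speeds.** Projection away from the boundary is a device from online tracking [12], and slow multiplicative growth goes back to [16]. We combine them as follows. The spectrum of $S_k$ stays in $[-\Lambda,\Lambda]$, so no direction can be badly violated for $m$ consecutive steps. On the other hand, $x_k$ grows by at most a factor $e$ in $m$ steps. A large violation therefore has no time to form.

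**Cost.** An iteration uses one application each of $\mathcal A$ and $\mathcal A^*$, and two eigendecompositions of order $d$.

### 2.2 Smooth objectives

**Assumption 2.** The function $f:\mathbb R^n_+\to(-\infty,+\infty]$ is convex and lower semicontinuous, and it is finite and $C^2$ on $\mathbb R^n_{++}$. There are $L,B>0$ such that, for every $i$, the following hold on $\mathbb R^n_{++}$.

1. The partial derivative $\partial_if$ is concave and nondecreasing in every coordinate.
2. $(\nabla^2f(x)\,x)_i\le L$ whenever $-L/2\le\partial_if(x)\le0$.
3. $\partial_if(x)\ge0$ whenever $x_i\ge B$.

Condition 1 is the positivity assumption. Conditions 2 and 3 fix the scales, and $B$ affects the complexity only logarithmically. By condition 3, replacing $x>0$ by $\min\{x,B\mathbf 1\}$ does not increase $f$. Convexity, lower semicontinuity and compactness then give a minimizer $x^\star\in[0,B]^n$. We write $f^\star=f(x^\star)$.

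> **Algorithm 2: accelerated entropic method with a floor.**
>
> *Input:* $L$, $B$, a horizon $N$, and $\zeta\in(0,1/2]$.
>
> Set $\Lambda=\lceil\log(N/\zeta)\rceil$, $m=160\Lambda$, $\theta=\Lambda/N$, $\kappa=1/(16\Lambda m^2)$, $\eta=\kappa/(\theta L)$ and $\tau=2\zeta B$.
>
> Set $y_0=2B\mathbf 1$ and $z_0=\tau\mathbf 1$.
>
> For $k=1,\dots,N$:
>
> 1. **Coupling.** $x_k=(1-\theta)y_{k-1}+\theta z_{k-1}$.
> 2. **Gradient.** $w_k=\eta\nabla f(x_k)+2\theta\mathbf 1$.
> 3. **Mirror update with floor.** $z_k=\max\{\tau\mathbf 1,\ z_{k-1}e^{-w_k}\}$.
> 4. **Averaging.** $y_k=(1-\theta)y_{k-1}+\theta z_k$.
>
> *Output:* $y_N$.

Apart from the floor and the small shift in Step 2, this is the Auslender–Teboulle–Tseng scheme [21] with a constant coupling weight. As in [23], the entropy is an auxiliary geometry: $f$ need not be globally smooth relative to it.

## 3 Convergence analysis

### 3.1 Positive semidefinite programs

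We first assume that the constraint violation is bounded and derive an energy inequality. The proofs for this subsection are in Appendix B.

**Lemma 1 (Energy inequality).** *Suppose that Assumption 1 holds, $0\le K\le N$, and $\mathcal Ax_k\preceq6I$ for all $k\le K$. Then*

$$
\sum_{k=1}^K\big(|x_k|-\operatorname{tr}Y_k\big)\ \ge\ \frac{\operatorname{tr}e^{S_K}-3}{\eta}-\frac1\beta. \tag{3}
$$

The difficulty is that a small rotation of $Y_k$ can multiply $h_{k,i}$ by a very large factor. We do not bound $h_k$. Instead, we charge each such jump to the distance moved by $Y_k^{1/2}$, which the energy controls.

The energy inequality bounds $S_K$ from above. Together with the floor, this closes the induction.

**Lemma 2 (The width regulates itself).** *Under Assumption 1, for every $0\le k\le N$,*

$$
\mathcal Ax_k\preceq6I\qquad\text{and}\qquad-\Lambda I\preceq S_k\preceq\Lambda I.
$$

**Theorem 1 (Width-independent acceleration).** *Suppose that Assumption 1 holds, and let*

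$$
\delta=\frac{\lceil1200\log(100ndN)\rceil\,\log(6n)}{N}<1 .
$$

*Then $x^\circ=\bar x/(1+\delta)$ and $Y^\circ=\bar Y/(1-\delta)$ are feasible for the two programs in (1), and*

$$
\mathbf 1^\top x^\circ\ \ge\ (1-3\delta)\operatorname{tr}Y^\circ .
$$

*In particular, for $\varepsilon\in(0,1)$, both programs are solved to relative accuracy $\varepsilon$ in*

$$
O\big(\varepsilon^{-1}\log(2n)\log(2nd/\varepsilon)\big)
$$

*iterations.*

### 3.2 Objectives with monotone concave gradients

Throughout this subsection, Assumption 2 holds, the parameters are those of Algorithm 2, and $N\ge20480\Lambda^3$. The proofs are in Appendix C.

**Lemma 3 (Bounded speeds).** *For every $k\ge1$ and every $i$:*

- (a) $w_{k,i}\ge-1/m$;
- (b) $\tau\le z_{k,i}\le2B/\theta$;
- (c) *either $w_{k,i}\le1/4$, or $z_{k,i}=z_{k-1,i}=\tau$.*

Monotonicity prevents a partial derivative from falling quickly, and concavity prevents it from rising abruptly. Hence a coordinate reaches the floor before its curvature can become harmful. This gives triangle scaling with exponent two along the iterates.

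**Lemma 4 (Scaling along the iterates).** *Let $\nu=\theta/\eta=409600\,L\Lambda^3\theta^2$. For every $k\ge1$,*

$$
D_f(y_k,x_k)\le\nu\,D(z_k,z_{k-1}).
$$

**Theorem 2 (Accelerated rate).** *With $\Delta_0=f(y_0)-f^\star$, Algorithm 2 satisfies*

$$
f(y_N)-f^\star\ \le\ \frac{3\cdot10^6\,L\Lambda^6\big(|x^\star|+2\zeta nB\big)}{N^2}+2\zeta\Delta_0 .
$$

The parameter $\zeta$ enters $\Lambda$ logarithmically, so the terms containing $\zeta$ can be made negligible at polylogarithmic cost.

## 4 Applications

Let $\Delta_n$ be the probability simplex. Consider the following problems over $p\in\Delta_n$.

**Classical–quantum channel capacity.** Given density matrices $\rho_1,\dots,\rho_n$, maximize

$$
\chi(p)=\mathsf S\Big(\sum_ip_i\rho_i\Big)-\sum_ip_i\mathsf S(\rho_i),\qquad \mathsf S(\rho)=-\operatorname{tr}\rho\log\rho .
$$

**Poisson likelihood.** Given a probability vector $b$ and nonzero vectors $a_j\ge0$, minimize $\varphi(p)=-\sum_jb_j\log\langle a_j,p\rangle$.

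**D-optimal design.** Given $M_i\succeq0$ of order $d$ with $\sum_iM_i\succ0$, minimize $\varphi(p)=-\frac1d\log\det\sum_ip_iM_i$.

The last two are the convex model problems of [23], in normalized form and with no upper box constraint. Multiplicative methods solve such problems in $O(\varepsilon^{-1}\log n)$ iterations [7, 11, 24].

**Corollary 1.** *Let $\varepsilon\in(0,1)$. For each of the three problems, Algorithm 2 applied to a homogenized objective returns $y_N$ such that $y_N/|y_N|$ is $\varepsilon$-optimal, after*

$$
N=O\big(\varepsilon^{-1/2}\log^3(2n/\varepsilon)\big)
$$

*gradient evaluations. The implied constant is absolute.*

The bound does not depend on the output dimension of the channel or on the smallest eigenvalue of any state. The proof is in Appendix D.

## 5 Conclusion

Positivity can replace both a width bound and a triangle-scaling assumption. It gives an $\tilde O(\varepsilon^{-1})$ iteration bound for positive SDPs and an $\tilde O(k^{-2})$ rate for objectives with monotone concave gradients.

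These results have limits. Theorem 1 counts iterations, and its iterations use eigendecompositions, whereas several earlier solvers use cheaper sketched exponentials. We prove no lower bounds, report no experiments, and have not optimized the large constants. Our arguments do not cover SDPs with a matrix covering constraint $\sum_ix_iA_i\succeq I$, or an analogue of Theorem 2 with a matrix variable.

## Appendix A: Common inequalities

We use three standard facts from [6]:

- the Golden–Thompson inequality $\operatorname{tr}e^{U+V}\le\operatorname{tr}(e^Ue^V)$;
- $\log X$ is operator monotone and operator concave on $X\succ0$;
- $-X^{-1}$ is operator monotone and operator concave on $X\succ0$.

**Lemma A.** *Let $Y,Z\succ0$, $x\ge0$ and $p,r\in\mathbb R^n$.*

1. $\|Y^{1/2}-Z^{1/2}\|_{\rm F}^2\le D(Y,Z)$.
2. $\big(\sum_ip_ir_iA_i\big)^2\preceq\big\|\sum_ip_i^2A_i\big\|\,\sum_ir_i^2A_i$.
3. $\sum_ix_i\big(\sqrt{\operatorname{tr}A_iY}-\sqrt{\operatorname{tr}A_iZ}\big)^2\le\|\mathcal Ax\|\,\|Y^{1/2}-Z^{1/2}\|_{\rm F}^2$.
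4. *If $U$ is Hermitian and $\|U\|\le1$, then $D(Y,e^{\log Y+U})\le\operatorname{tr}(YU^2)$.*
5. *If $H$ is symmetric with nonnegative entries and $z>0$, then $r^\top Hr\le\sum_ir_i^2(Hz)_i/z_i$.*

*Proof.* (1) For scalars, $\log(a/b)\ge2(1-\sqrt{b/a})$ gives $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. Apply this to each pair of eigenvalues of $Y$ and $Z$. Then sum, with weights equal to the squared moduli of the inner products of the corresponding eigenvectors.

(2) For vectors $u,v$, Cauchy–Schwarz gives

$$
\Big|\sum_ip_ir_i\,u^*A_iv\Big|^2\le\Big(\sum_ip_i^2\,u^*A_iu\Big)\Big(\sum_ir_i^2\,v^*A_iv\Big).
$$

Maximize over unit vectors $u$.

(3) We have $\sqrt{\operatorname{tr}A_iY}=\|A_i^{1/2}Y^{1/2}\|_{\rm F}$. By the triangle inequality, the left side is at most $\operatorname{tr}\big(\mathcal Ax\,(Y^{1/2}-Z^{1/2})^2\big)$.

(4) The left side equals $\operatorname{tr}e^{\log Y+U}-\operatorname{tr}Y-\operatorname{tr}(YU)$. Use Golden–Thompson and $e^U\preceq I+U+U^2$.

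(5) Use $2r_ir_j\le r_i^2z_j/z_i+r_j^2z_i/z_j$. ∎

## Appendix B: Convergence analysis for positive semidefinite programs

The parameters are those of Algorithm 1. The initialization gives $\mathcal Ax_0\preceq I$, $|x_0|\le1$ and $\operatorname{tr}e^{S_0}=1$. Since $h_k\ge0$, we also have

$$
0<x_k\le e^\beta x_{k-1},\qquad S_k\succeq\hat S_k,\qquad S_k\succeq-\Lambda I. \tag{4}
$$

The last inequality also holds for $k=0$.

### B.1 Energy inequality

*Proof of Lemma 1.* The case $K=0$ is immediate. Put $Z_k=e^{S_k}$, $\hat Z_k=e^{\hat S_k}$ and $\xi=de^{-\Lambda}$. Then $N\xi\le1/100$. The floor changes at most $d$ eigenvalues, and each changed eigenvalue of $Z_k$ equals $e^{-\Lambda}$. Hence

$$
\operatorname{tr}Z_k-\operatorname{tr}\hat Z_k\le\xi,\qquad\|Z_k^{1/2}-\hat Z_k^{1/2}\|_{\rm F}^2\le\xi. \tag{5}
$$

Define

$$
r_k=\sqrt{x_k}-\sqrt{x_{k-1}},\quad a_k=\sum_ir_{k,i}^2,\quad b_k=\|Y_k^{1/2}-Z_{k-1}^{1/2}\|_{\rm F}^2,\quad E_k=D(Y_k,\hat Z_k).
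$$

By (4), $r_{k,i}^2\le x_{k-1,i}$.

**Step 1: one-step estimate.** The updates give the identities

$$
\beta\langle x_k,\mathbf 1-h_k\rangle=D(x_k,x_{k-1})+|x_k|-|x_{k-1}|,
$$

$$
\eta\operatorname{tr}\big(Y_k(\mathcal Ax_k-I)\big)=D(Y_k,Z_{k-1})-E_k+\operatorname{tr}\hat Z_k-\operatorname{tr}Z_{k-1}.
$$

Divide them by $\beta$ and $\eta$, respectively, and add. The terms $\langle x_k,h_k\rangle$ and $\operatorname{tr}(Y_k\mathcal Ax_k)$ cancel. Lemma A(1) and (5) yield

$$
|x_k|-\operatorname{tr}Y_k\ge\frac{a_k+|x_k|-|x_{k-1}|}{\beta}+\frac{b_k-E_k+\operatorname{tr}Z_k-\operatorname{tr}Z_{k-1}-\xi}{\eta}. \tag{6}
$$

**Step 2: prediction error.** Let $U=\hat S_k-\log Y_k=\eta\mathcal A(x_k-x_{k-1})$. For $k\le K$ we have $\|U\|\le6\eta\le1$. Write $x_k-x_{k-1}=p\,r_k$ with $p=\sqrt{x_k}+\sqrt{x_{k-1}}$. Then

$$
\sum_ip_i^2A_i\preceq2\mathcal Ax_k+2\mathcal Ax_{k-1}\preceq24I .
$$

Parts (4) and (2) of Lemma A give

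$$
E_k\le24\eta^2\sum_ir_{k,i}^2h_{k,i}. \tag{7}
$$

For $k=1$, the sum is at most $\langle x_0,h_1\rangle\le\operatorname{tr}Y_1\le1$, because $\mathcal Ax_0\preceq I$ and $\log Y_1\preceq S_0$. Thus $E_1\le24\eta^2$.

**Step 3: large coordinates of $h$.** For $k\ge2$, we claim that

$$
r_{k,i}^2h_{k-1,i}\le\frac2\beta\big(r_{k,i}^2+r_{k-1,i}^2\big). \tag{8}
$$

Let $s=\beta h_{k-1,i}$. If $s\le2$, the claim is immediate. If $s>2$, use $x_{k-1,i}=x_{k-2,i}e^{\beta-s}$ and $\beta\le0.01$ to obtain

$$
\beta\,r_{k,i}^2h_{k-1,i}\le x_{k-2,i}\,se^{\beta-s}\le0.3\,x_{k-2,i}\le x_{k-2,i}\big(1-e^{(\beta-s)/2}\big)^2=r_{k-1,i}^2 .
$$

This proves (8).

**Step 4: jumps of $h$.** We have $h_{k,i}\le2h_{k-1,i}+2(\sqrt{h_{k,i}}-\sqrt{h_{k-1,i}})^2$. Use (8) on the first term. On the second, use $r_{k,i}^2\le x_{k-1,i}$ and Lemma A(3). This gives

$$
\sum_ir_{k,i}^2h_{k,i}\le\frac4\beta(a_k+a_{k-1})+12\,\|Y_k^{1/2}-Y_{k-1}^{1/2}\|_{\rm F}^2 .
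$$

Apply the triangle inequality to the square roots of $Y_k$, $Z_{k-1}$, $\hat Z_{k-1}$ and $Y_{k-1}$. By (5) and Lemma A(1),

$$
\|Y_k^{1/2}-Y_{k-1}^{1/2}\|_{\rm F}^2\le3(b_k+\xi+E_{k-1}).
$$

Substituting into (7), we get, for $2\le k\le K$,

$$
E_k\le\frac{96\eta^2}{\beta}(a_k+a_{k-1})+864\eta^2(b_k+\xi+E_{k-1}).
$$

**Step 5: summation.** All sums in this step run over $1\le k\le K$. The preceding bounds give

$$
\sum E_k\le24\eta^2+\frac{192\eta^2}{\beta}\sum a_k+864\eta^2\Big(\sum b_k+K\xi+\sum E_k\Big).
$$

Each of $24\eta^2$, $192\eta$ and $864\eta^2$ is at most $1/2$. Therefore

$$
\sum E_k\le1+\frac\eta\beta\sum a_k+\sum b_k+K\xi .
$$

Summing (6) and inserting this bound yields

$$
\sum\big(|x_k|-\operatorname{tr}Y_k\big)\ge\frac{|x_K|-|x_0|}{\beta}+\frac{\operatorname{tr}Z_K-2-2K\xi}{\eta}.
$$

Since $|x_0|\le1$ and $2K\xi\le1$, this proves (3). ∎

### B.2 Width bound

*Proof of Lemma 2.* Suppose that $\mathcal Ax_j\preceq6I$ for all $j\le K$. Then $x_{j,i}\le6/\|A_i\|\le6$, so $|x_j|\le6n$. Lemma 1 gives

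$$
\operatorname{tr}e^{S_K}\le3+\eta m+6\eta nN\le4+3\Lambda+nN\le e^\Lambda .
$$

The last step uses $e^\Lambda=100ndN$ and $\Lambda\le e^\Lambda/20$. Hence

$$
S_K\preceq\Lambda I. \tag{9}
$$

It remains to prove $\mathcal Ax_k\preceq6I$ by induction on $k$. For $k\le m$, (4) gives $\mathcal Ax_k\preceq e\,\mathcal Ax_0\preceq eI$.

Let $k>m$, and assume the bound for all smaller indices. Suppose that $v^*\mathcal Ax_kv>6$ for some unit vector $v$. For $k-m\le j\le k-1$, (4) gives $x_j\ge x_k/e$. As every $A_i$ is positive semidefinite,

$$
v^*\mathcal Ax_jv>6/e>2 .
$$

Since $S_j\succeq S_{j-1}+\eta(\mathcal Ax_j-I)$, summing over these $m$ indices gives

$$
v^*S_{k-1}v\ge v^*S_{k-m-1}v+\eta m\ge-\Lambda+3\Lambda .
$$

This contradicts (9) with $K=k-1$. ∎

### B.3 Primal and dual certificates

*Proof of Theorem 1.* Note that $\delta=m\log(6n)/N$.

**Packing feasibility.** We have $S_N\succeq S_0+\eta N(\mathcal A\bar x-I)$. By Lemma 2,

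$$
\mathcal A\bar x\preceq\Big(1+\frac{2\Lambda}{\eta N}\Big)I\preceq(1+\delta)I .
$$

**Covering feasibility.** The vector update telescopes, and $x_{N,i}/x_{0,i}\le6n$. Hence

$$
\operatorname{tr}(A_i\bar Y)=1-\frac{\log(x_{N,i}/x_{0,i})}{\beta N}\ge1-\delta .
$$

**Objective values.** Lemma 1 with $K=N$ gives

$$
|\bar x|-\operatorname{tr}\bar Y\ge-\frac{m+3/\eta}{N}\ge-\delta ,
$$

because $3/\eta\le m/\Lambda\le m/4$ and $\log(6n)>5/4$. Choose $i$ with $\|A_i\|=1$. Then $\operatorname{tr}Y^\circ\ge\operatorname{tr}(A_iY^\circ)\ge1$, and so

$$
|x^\circ|\ge\frac{(1-\delta)\operatorname{tr}Y^\circ-\delta}{1+\delta}\ge\frac{1-2\delta}{1+\delta}\operatorname{tr}Y^\circ\ge(1-3\delta)\operatorname{tr}Y^\circ .
$$

Weak duality places both optimal values between $|x^\circ|$ and $\operatorname{tr}Y^\circ$. Finally, $\delta\le\varepsilon/6$ holds for $N=\lceil C\varepsilon^{-1}\log(2n)\log(2nd/\varepsilon)\rceil$ with a sufficiently large absolute constant $C$. ∎

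## Appendix C: Convergence analysis for smooth objectives

The parameters are now those of Algorithm 2. Put

$$
F(x)=f(x)+2\nu|x|,\qquad G=\nabla F,\qquad H=\nabla^2f .
$$

Then $w_k=\eta G(x_k)$. Each $G_i$ is concave and nondecreasing, and $H$ has nonnegative entries. The condition $N\ge20480\Lambda^3$ means $\theta\le1/(128\Lambda m)$. Together with the definitions, it gives

$$
\frac1{m\eta}\le\frac L8,\qquad\nu\le\frac L{1024},\qquad m\theta\le\frac1{128},\qquad\frac{2B}\theta\le\tau e^\Lambda. \tag{10}
$$

We extend the sequences to $k\le0$ by

$$
z_k=\tau\mathbf 1,\qquad x_k=y_k=\tau\mathbf 1+(1-\theta)^k(y_0-\tau\mathbf 1).
$$

For these indices $x_k\ge B\mathbf 1$, so $w_k\ge0$. Thus the recursions of Algorithm 2 and assertions (a)–(c) of Lemma 3 hold for all $k\le0$.

### C.1 Slow decrease of the gradient

**Lemma C.** *If $x>0$, $\eta G_i(x)\ge-1/m$ and $0\le j\le m$, then*

$$
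\min\{\eta G_i((1-\theta)^jx),0\}\ge\min\{\eta G_i(x),0\}-2\kappa j .
$$

*Proof.* The function $\gamma(s)=\min\{G_i(e^{-s}x),0\}$ is locally Lipschitz, and $\gamma(0)\ge-L/8$ by (10). If $-L/4\le\gamma(s)<0$, then

$$
\partial_if(e^{-s}x)=\gamma(s)-2\nu\in[-L/2,0],
$$

so Assumption 2(2) gives $\gamma'(s)\ge-L$. Consequently $\gamma(s)\ge\gamma(0)-Ls$ for $0\le s\le1/8$. Take $s=-j\log(1-\theta)\le2j\theta\le1/8$, and use $\eta\theta L=\kappa$. ∎

### C.2 Bounded speeds

*Proof of Lemma 3.* Fix $k\ge1$ and assume (a)–(c) for all $j<k$. For these indices,

$$
e^{-1/4}z_{j-1}\le z_j\le e^{1/m}z_{j-1}. \tag{11}
$$

Since $y_j=x_j+\theta(z_j-z_{j-1})$, the coupling step can be written as

$$
x_{j+1}=(1-\theta)x_j+\theta\hat z_j,\qquad\hat z_j=z_j+(1-\theta)(z_j-z_{j-1}).
$$

By (11),

$$
0.7z_j\le\hat z_j\le2z_{j-1}\qquad(j<k). \tag{12}
$$

**Assertion (a).** By (12), $x_{j+1}\ge(1-\theta)x_j$ for $j<k$. Monotonicity and Lemma C give

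$$
\min\{w_{j+1,i},0\}\ge\min\{w_{j,i},0\}-2\kappa .
$$

Suppose that $w_{k,i}<-1/m$. For $k-4\Lambda m\le j<k$, we then have

$$
w_{j,i}<-\frac1m+8\kappa\Lambda m=-\frac1{2m}.
$$

These $4\Lambda m$ steps force $z_{k-1,i}\ge\tau e^{2\Lambda}$. This contradicts (b) at index $k-1$ and (10).

**Assertion (b).** If $z_{k,i}>z_{k-1,i}$, then $w_{k,i}<0$, and so $\partial_if(x_k)<0$. Assumption 2(3) gives $\theta z_{k-1,i}\le x_{k,i}<B$. By (a), $z_{k,i}\le e^{1/m}B/\theta\le2B/\theta$. Otherwise, (b) follows from the induction hypothesis.

**A curvature estimate.** We claim that, for $j\le k$ and every $\xi$ with $x_j-\theta z_{j-1}\le\xi\le x_j+\theta z_{j-1}$,

$$
\eta\theta\,\big(H(\xi)z_{j-1}\big)_i\le\frac5m\Big(w_{j,i}+\frac2m\Big). \tag{13}
$$

Write $z=z_{j-1}$ and $q=(1-\theta)^mx_{j-m}$. For $j-m\le r<j$, (11) and (12) give $\hat z_r\ge0.7z/e$. Also, $(1-\theta)^m\ge127/128$. Unrolling the recursion for $m$ steps yields

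$$
x_j\ge q+\frac{\theta m}{4}\,z .
$$

Let $s_0=\theta$ and $s_1=\theta(m/4-1)$. Then

$$
\xi-s_0z\le x_j,\qquad\xi-s_1z\ge q>0,\qquad s_1-s_0\ge\theta m/5 .
$$

The function $s\mapsto G_i(\xi-sz)$ is concave on $[0,s_1]$. Concavity followed by monotonicity gives

$$
\big(H(\xi)z\big)_i\le\frac{G_i(\xi-s_0z)-G_i(\xi-s_1z)}{s_1-s_0}\le\frac{5\,(G_i(x_j)-G_i(q))}{\theta m}.
$$

By Lemma C and (a) at index $j-m$, we have $\eta G_i(q)\ge-1/m-2\kappa m\ge-2/m$. This proves (13).

**Assertion (c).** For $j<k$, (12) gives $x_{j+1}\le x_j+2\theta z_{j-1}$. Monotonicity, concavity and (13) with $\xi=x_j$ imply

$$
w_{j+1,i}+\frac2m\le\Big(1+\frac{10}m\Big)\Big(w_{j,i}+\frac2m\Big).
$$

Suppose that $w_{k,i}>1/4$. For $k-m/10\le j<k$, we then have

$$
w_{j,i}\ge\frac1{4e}-\frac2m\ge\frac1{16}.
$$

There are $m/10=16\Lambda$ such steps. Thus

$$
z_{k-1,i}\le\max\{\tau,\ e^{-\Lambda}\cdot2B/\theta\}=\tau .
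$$

Since $w_{k,i}>0$, also $z_{k,i}=\tau$. This completes the induction. ∎

In particular, (11) and (13) hold at every index.

### C.3 Scaling and telescoping

*Proof of Lemma 4.* Put $v=z_k-z_{k-1}$, so that $y_k=x_k+\theta v$. By (11), every $\xi$ on the segment from $x_k$ to $y_k$ is admissible in (13). If $v_i\ne0$, then $w_{k,i}\le1/4$ by Lemma 3(c), and (13) gives

$$
\eta\theta\,(H(\xi)z_{k-1})_i\le\tfrac12 .
$$

Taylor's formula and Lemma A(5) now yield

$$
D_f(y_k,x_k)\le\frac{\theta^2}{2}\cdot\frac1{2\eta\theta}\sum_i\frac{v_i^2}{z_{k-1,i}}=\frac\nu4\sum_i\frac{v_i^2}{z_{k-1,i}} .
$$

On the other hand, $z_k\le2z_{k-1}$ implies $D(z_k,z_{k-1})\ge\frac14\sum_iv_i^2/z_{k-1,i}$. ∎

*Proof of Theorem 2.* Let $u=(1-\zeta)x^\star+\zeta y_0$. Then

$$
\tau\mathbf 1\le u\le2B\mathbf 1,\qquad f(u)\le f^\star+\zeta\Delta_0,\qquad|u|\le|x^\star|+\zeta|y_0| .
$$

Put $D_k=D(u,z_k)$. Since $\log(u_i/z_{k,i})\le\Lambda$ by (10), we have $D_k\le\Lambda|u|+|z_k|$.

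The point $z_k$ minimizes $\langle w_k,z\rangle+D(z,z_{k-1})$ over $z\ge\tau\mathbf 1$. The three-point inequality gives

$$
\langle w_k,z_k-u\rangle+D(z_k,z_{k-1})\le D_{k-1}-D_k .
$$

Let $\ell_k$ be the linearization of $F$ at $x_k$. By Lemma 4 and convexity,

$$
\begin{aligned}
F(y_k)&\le(1-\theta)\ell_k(y_{k-1})+\theta\ell_k(z_k)+\nu D(z_k,z_{k-1})\\
&\le(1-\theta)F(y_{k-1})+\theta F(u)+\nu(D_{k-1}-D_k).
\end{aligned}
$$

Hence $V_k=F(y_k)-F(u)+\nu D_k$ satisfies

$$
V_k\le(1-\theta)V_{k-1}+\theta\nu\big(\Lambda|u|+|z_{k-1}|\big).
$$

To unroll this recursion, we use three bounds:

- $(1-\theta)^N\le e^{-\Lambda}\le\zeta$;
- $V_0\le\Delta_0+3\nu|y_0|+\nu\Lambda|u|$;
- $\sum_{k=1}^N\theta(1-\theta)^{N-k}|z_{k-1}|\le2|y_N|$, which follows from $z_{k-1}\le2z_k$ and the averaging step.

They give

$$
F(y_N)-F(u)\le\zeta\big(\Delta_0+3\nu|y_0|+\nu\Lambda|u|\big)+\nu\Lambda|u|+2\nu|y_N| .
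$$

The term $2\nu|y_N|$ cancels against the linear term in $F(y_N)$. Therefore

$$
f(y_N)-f^\star\le2\zeta\Delta_0+7\nu\Lambda\big(|x^\star|+\zeta|y_0|\big).
$$

It remains to substitute $\nu=409600\,L\Lambda^5/N^2$ and $|y_0|=2nB$. ∎

## Appendix D: Proof of Corollary 1

**Channel capacity.** Restrict all matrices to the support of $\sum_i\rho_i$. Put $M(x)=\sum_ix_i\rho_i$ and

$$
f(x)=\operatorname{tr}\big(M(x)\log M(x)-M(x)\big)+\sum_ix_i\mathsf S(\rho_i).
$$

This function is convex, and

$$
\partial_if(x)=\operatorname{tr}(\rho_i\log M(x))+\mathsf S(\rho_i).
$$

By operator concavity and monotonicity of the logarithm, $\partial_if$ is concave and nondecreasing. The identity $\partial_if(sx)=\partial_if(x)+\log s$ gives $\nabla^2f(x)x=\mathbf 1$. Moreover, $M(x)\succeq x_i\rho_i$ gives $\partial_if(x)\ge\log x_i$. Thus Assumption 2 holds with $L=B=1$.

For $p\in\Delta_n$ and $s>0$,

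$$
f(sp)=s\log s-s-s\chi(p)\ge-e^{\chi(p)},
$$

with equality exactly at $s=e^{\chi(p)}$. Let $\chi^\star=\max_p\chi(p)\in[0,\log n]$. Then

$$
f^\star=-e^{\chi^\star},\qquad|x^\star|=e^{\chi^\star}\ge1,\qquad\Delta_0\le2n\log(2n)\le4n^2 .
$$

**Poisson likelihood and D-optimal design.** Extend $\varphi$ to the orthant by the same formula, and put $f(x)=|x|+\varphi(x)$ and $h=-\nabla\varphi$. In the two cases,

$$
h_i(x)=\sum_j\frac{b_ja_{j,i}}{\langle a_j,x\rangle}\qquad\text{and}\qquad h_i(x)=\frac1d\operatorname{tr}\Big(M_i\Big(\sum_jx_jM_j\Big)^{-1}\Big).
$$

Each $h_i$ is nonnegative, convex, nonincreasing and homogeneous of degree $-1$, and $\langle x,h(x)\rangle=1$. Hence $\nabla^2f(x)x=h(x)$ and $h_i(x)\le1/x_i$. Assumption 2 therefore holds with $L=2$ and $B=1$.

For $p\in\Delta_n$ and $s>0$,

$$
f(sp)=s-\log s+\varphi(p)\ge1+\varphi(p),
$$

with equality exactly at $s=1$. Thus $|x^\star|=1$. Since $\varphi$ is nonincreasing and $x^\star\le y_0$, we also have $\Delta_0\le2n$.

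**Choice of parameters.** In all three cases, take $\zeta=\varepsilon/(32n^2)$ and

$$
N=\lceil C\varepsilon^{-1/2}\log^3(2n/\varepsilon)\rceil,
$$

with a sufficiently large absolute constant $C$. Then $N\ge20480\Lambda^3$, and Theorem 2 gives

$$
f(y_N)-f^\star\le\frac\varepsilon2\,|x^\star| .
$$

Let $p=y_N/|y_N|$. For the channel, this gives $e^{\chi(p)}\ge(1-\varepsilon/2)e^{\chi^\star}$, so $\chi^\star-\chi(p)\le\varepsilon$. For the other two problems, it gives $\varphi(p)-\min_{\Delta_n}\varphi\le\varepsilon/2$. ∎
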